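\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem*{claim}{Claim}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{\textbf{#1}}}

\title[Sparsity of postcritically finite maps]{Sparsity of postcritically finite maps of $\mathbb{P}^k$:\\ An algebraic approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

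\begin{abstract}
Gauthier, Taflin and Vigny proved that, for all $k,d\geq2$, the postcritically finite maps are not Zariski dense among the endomorphisms of $\mathbb{P}^k$ of degree $d$. We give a short algebraic proof, which uses no heights, no equidistribution and no bifurcation theory. It yields a stronger statement: for $f$ in a dense Zariski open set, every iterate of $f$ maps the critical hypersurface birationally onto its image.

The argument is a comparison of degrees of tangent vectors to the fiber product $\{f^N(x)=f^N(y)\}$. Its main tools are B\'ezout's inequality, Siu's bigness criterion and Jouanolou's theorem on Pfaff equations.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $k,d\geq2$ be integers and let $\End_d^k$ be the variety of endomorphisms of algebraic degree $d$ of the complex projective space $\Pb^k$. The critical set $C$ of a map $f\in\End_d^k$ is a hypersurface, and so are its images
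\[C_n:=f^n(C),\qquad n\geq0.\]
One calls $f$ \emph{postcritically finite} (PCF) when $\bigcup_{n\geq1}C_n$ is algebraic, or equivalently when $C_m\subseteq C_n$ for some $m>n\geq0$. This article gives a short proof of the main theorem of Gauthier, Taflin and Vigny \cite{GTV}.

\begin{Theorem}[Sparsity]\label{thm:sparse}
For all $k,d\geq2$, the PCF maps lie in a proper Zariski closed subset of $\End_d^k$.
\end{Theorem}

The problem was raised by Ingram, Ramadas and Silverman \cite{IRS}, who treated the maps of degree $d\geq3$ whose critical set becomes periodic after at most two steps. The proof in \cite{GTV} has an arithmetic half and a dynamical half. Height inequalities and arithmetic equidistribution show that a Zariski dense set of PCF maps would accumulate on the whole support of the bifurcation measure. Blenders, stability theory and the rigidity of multipliers then give a Euclidean open subset of this support without PCF maps. Gauthier and Taflin \cite{GT} have recently extended this method to other subvarieties of bounded degree. Their theorem on special curves contains the case $k=2$ of Theorem~\ref{thm:sparse}, and it also rests on equidistribution and blenders. We know of no earlier proof that avoids them.

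\medskip

We obtain Theorem~\ref{thm:sparse} from a more precise statement.

\begin{Theorem}[Maximal growth of the postcritical set]\label{thm:growth}
For all $k,d\geq2$, there is a non-empty Zariski open set $U\subset\End_d^k$ such that, for every $f\in U$, the hypersurface $C$ is irreducible and $f^n:C\to C_n$ is birational for every $n\geq1$. In particular, $\deg C_n=d^{(k-1)n}\deg C$ for all $n$.
\end{Theorem}

The idea of proving this birationality for a fixed $n$, by semicontinuity from one example, comes from \cite{IRS}, where it is carried out for $n\leq2$ and $d\geq3$. Zhang \cite{Zhang} proves the case $n=1$ in all degrees. We give an example for each $n$, which settles the case of very general maps. The real issue is to find one open set that works for all $n$.

Suppose that birationality first fails at a very late time $n$, and fix $N$ much smaller than $n$. The pairs of critical points identified by $f^n$ form a variety whose degree is bounded independently of $n$. Applying $f^{n-N}$ to these pairs gives a hypersurface $W$ in the fiber product $\{f^N(x)=f^N(y)\}$. Define the \emph{slope} of a curve of tangent vectors as the degree of the vector divided by the degree of its base point. We compare two facts.
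\begin{itemize}
\item The tangent vectors to $W$ move in curves of slope less than $2$, because $W$ comes from a variety of bounded degree through a map of large degree.
\item When $N$ is large, the ramification of $f^N$ forces the curves of slope less than $2$ in a general surface section of the fiber product to satisfy a differential equation.
\end{itemize}
The second fact survives after imposing one differential equation, so $W$ has to satisfy two independent ones. This is too many for a family of hypersurfaces of unbounded degree.

This scheme is adapted from Bogomolov's proof \cite{Bogomolov} that curves of given genus form a bounded family on a surface of general type with $c_1^2>c_2$. Like the usual form of his argument, ours appeals to Jouanolou's theorem \cite{Jouanolou}. Producing differential equations with Siu's criterion is standard in the study of hyperbolicity, see e.g.\ \cite{Diverio}. Apart from these two general results, we only need basic algebraic geometry. No result of \cite{GTV} is used. The other theorems of that paper, on the critical height, the bifurcation measure and preperiodic critical points of polynomial maps, are not reproved here.

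\subsection*{Organization of the article}
Section~\ref{sec:tools} fixes the notation and states the tools. Section~\ref{sec:generic} describes the critical set of a very general map. Section~\ref{sec:positivity} contains the degree estimate on the fiber product. In Section~\ref{sec:proof} we construct the curves of small slope and prove Theorems~\ref{thm:sparse} and~\ref{thm:growth}.

\section{Tangent varieties and their degrees}\label{sec:tools}

\subsection{Notations}\label{sec:notation}
Topological terms refer to the Zariski topology unless otherwise stated. We use the same letter for a non-zero vector and for the point of projective space it defines. On a product $\Pb^m\times\Pb^m$, we write $H$ and $\xi$ for the hyperplane classes of the first and second factors. The slope of a curve $\gamma$ is thus $(\xi\cdot\gamma)/(H\cdot\gamma)$.

For an irreducible subvariety $V\subset\Pb^m$, let $\widehat V\subset\Pb^m\times\Pb^m$ be the closure of the set of pairs $(z,w)$ such that $z$ is a smooth point of $V$ and $w$ is tangent at $z$ to the affine cone over $V$. It is irreducible of dimension $2\dim V$. We use two elementary facts.
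\begin{enumerate}
\item[(T)] Let $G$ be a homogeneous polynomial map of positive degree with no zero on $V$. Then $V\to G(V)$ is finite. By generic smoothness, for general $z\in V$ the differential $D_zG$ is an isomorphism between the tangent spaces of the cones over $V$ and $G(V)$. In particular, $(z,w)\mapsto(G(z),D_zG\,w)$ is a dominant rational map $\widehat V\dashrightarrow\widehat{G(V)}$.
\item[(D)] Let $z,w$ be morphisms from a smooth projective curve to $\Pb^m$, and let $M$ be a matrix of forms of degree $e$ with $M(z)w\not\equiv0$. The morphism defined by $M(z)w$ has degree at most $e\deg z+\deg w$, with equality if $M(z)w$ vanishes nowhere. Here the degree of a morphism is that of the pull-back of $\mathcal O(1)$.
\end{enumerate}

\subsection{The inequalities of B\'ezout and Siu}
We need the following standard form of B\'ezout's inequality, compare \cite[\S12.3]{Fulton}.

\begin{lemma}\label{lem:bezout}
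Let $Y\subset\Pb^m\times\Pb^m$ be irreducible and let $B\subset Y$ be the common zero set of some forms of bidegree $(a,b)$. Let $\Gamma_1,\ldots,\Gamma_p$ be distinct irreducible components of $B$, all of codimension $c$ in $Y$. For every monomial $\Theta$ in $H,\xi$ of degree $\dim Y-c$,
\[\sum_j\Theta\cdot\Gamma_j\leq\Theta\cdot(aH+b\xi)^c\cdot Y.\]
\end{lemma}

\begin{proof}
Starting from the cycle $Y$, repeat $c$ times the following operation: discard the components contained in $B$, and intersect the others with a general linear combination of the forms. An irreducible set that strictly contains $\Gamma_j$ is not contained in $B$, so it is never discarded. Hence each $\Gamma_j$ is a component of the final cycle. Since $H$ and $\xi$ are nef, discarding components cannot increase the intersection numbers.
\end{proof}

\begin{theorem}[{Siu, see \cite[Theorem~2.2.15]{Lazarsfeld}}]\label{thm:siu}
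Let $L,L'$ be nef line bundles on an integral projective variety of dimension $r$. If $L^r>r\,L^{r-1}\cdot L'$, then $L-L'$ is big. In particular, some positive multiple of $L-L'$ has a non-zero section.
\end{theorem}

We apply this over the function field of a complex variety. That case follows from the complex one: the algebraic closure of the field is isomorphic to $\C$, and the geometric components are conjugate, so they all satisfy the inequality.

\subsection{Hypersurfaces satisfying a differential equation}

\begin{theorem}[Jouanolou \cite{Jouanolou}, see also \cite{Ghys}]\label{thm:jouanolou}
Let $M$ be a connected complex projective manifold and let $\theta\neq0$ be a holomorphic $1$-form on $M$ with values in a line bundle, not assumed integrable. If $\theta$ pulls back to zero on the smooth parts of infinitely many irreducible hypersurfaces, then $\theta\wedge dg=0$ for some non-constant rational function $g$.
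\end{theorem}

\begin{lemma}\label{lem:web}
Let $\omega(y,v)$ be a non-zero bihomogeneous form on $\Pb^k\times\Pb^k$. The irreducible hypersurfaces $V\subset\Pb^k$ such that $\omega$ vanishes on $\widehat V$ have bounded degree.
\end{lemma}

\begin{proof}
Suppose that $V_1,V_2,\ldots$ are such hypersurfaces, with $\deg V_j\to\infty$. We may assume that they all meet the open set $O:=\{y:\omega(y,\cdot)\neq0\}$. Consider the pairs $(y,\ell)$, where $y\in O$ and $\ell$ is a linear factor of $\omega(y,\cdot)$, up to scale, with $\ell(y)=0$. There are finitely many for each $y$, so their closure in $\Pb^k\times\check\Pb^k$ has dimension at most $k$. It contains the graphs of the Gauss maps of the $V_j$. After passing to a subsequence, these graphs lie in one irreducible component, which must then dominate $\Pb^k$.

Let $M$ be a resolution of this component and $\pi:M\to\Pb^k$ the projection, which is generically finite. For large $j$, the graph over $V_j$ has a strict transform $V'_j$, which is a hypersurface of $M$. The form $\theta:=\ell(dy)$, with values in $\mathcal O(1,1)$, is non-zero on $M$ and pulls back to zero on each $V'_j$. Let $g$ be given by Theorem~\ref{thm:jouanolou}. For large $j$, at a general point of $V'_j$ the form $\theta$ is non-zero and $g$ is regular, so $g$ is constant on $V'_j$. Thus the $V'_j$ are components of members of a pencil, and $\deg V_j=\pi^*\mathcal O(1)^{k-1}\cdot V'_j$ is bounded. This is a contradiction.
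\end{proof}

\section{The critical set of a very general map}\label{sec:generic}

We work with homogeneous lifts. Let $\E$ be the set of homogeneous polynomial maps $F:\C^{k+1}\to\C^{k+1}$ of degree $d$ with $F^{-1}(0)=\{0\}$. It is an open subset of a vector space. For $F\in\E$, we denote by $f$ the induced endomorphism of $\Pb^k$. Its critical set $C$ is the zero set of $J_F(y):=\det D_yF$, a form of degree $(k+1)(d-1)$. The adjugate matrix $\adj(D_yF)$ has entries of degree $k(d-1)$.

\begin{proposition}\label{prop:generic}
For each $n\geq1$, the following properties hold on a non-empty open subset of $\E$.
\begin{itemize}
\item[(G1)] The form $J_F$ is irreducible.
\item[(G2)] The set
\[\Sigma_F:=\{(y,v)\in\Pb^k\times\Pb^k:\ D_{F(y)}F\,v=0,\ \ \adj(D_yF)\,v=0\}\]
has dimension at most $k-3$. For $k=2$, this means that it is empty.
\item[(G3)$_n$] The map $f^n:C\to C_n$ is birational.
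\end{itemize}
\end{proposition}

Property (G1) is known \cite{IRS,OW}, and we include a short proof. It implies that $D_yF$ has rank $k$ at every smooth point of $C$. Note also that (G3)$_n$ implies (G3)$_m$ for $m\leq n$ and, by the projection formula,
\begin{equation}\label{eq:degree}
\deg C_n=d^{(k-1)n}\deg C.
\end{equation}

\begin{proof}
\textbf{Proof of (G1).} The forms $D_yP\,v$, with $P$ homogeneous of degree $d$, make up a linear system of bidegree $(d-1,1)$ on $\Pb^k\times\Pb^k$. It has no base point, as one sees by taking for $P$ the powers of linear forms. By Bertini's theorem, for general $F$ the set
\[K:=\{(y,v):D_yF\,v=0\}\]
is a smooth complete intersection of ample divisors, of dimension $k-1\geq1$. It is therefore connected, hence irreducible. The projection $K\to C$ is onto and has linear fibers, so it is birational. Thus $C$ is irreducible, of degree
\[H^{k-1}\cdot((d-1)H+\xi)^{k+1}=(k+1)(d-1)=\deg J_F.\]

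\smallskip
\noindent\textbf{Proof of (G2).} The condition is open by semicontinuity of fiber dimension, so one example suffices. Take $F$ general as above. The set $\Sigma':=\{(y,v):\adj(D_yF)\,v=0\}$ is a proper closed subset of $C\times\Pb^k$, so $\dim\Sigma'\leq2k-2$. For $A\in\mathrm{GL}_{k+1}(\C)$, the change of variable $v\mapsto A^{-1}v$ identifies $\Sigma_{A\circ F}$ with
\[\{(y,v)\in\Sigma':\ (f(y),v)\in A^{-1}K\}.\]
By Euler's identity, $K$ lies in the complement of the diagonal, on which $\mathrm{GL}_{k+1}(\C)$ acts transitively. By Kleiman's theorem on general translates \cite{Kleiman}, for general $A$ this set has dimension at most $(2k-2)+(k-1)-2k=k-3$.

\smallskip
\noindent\textbf{Proof of (G3)$_n$.} In affine coordinates $(p,q)\in\C^{k-1}\times\C$, put $l(p):=1+p_1+\cdots+p_{k-1}$ and
\[f_t(p,q):=\big(p_1^d,\ldots,p_{k-1}^d,\ q^d-dq+t\,l(p)\big),\qquad t\in\C.\]
This map extends to an element of $\End_d^k$ which preserves the hyperplane at infinity. Near $c:=(1,\ldots,1)$, its critical divisor is the reduced hyperplane $\{q=1\}$, on which $f_t^n$ is an immersion at $c$.

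We claim that, for general $t$, no other critical point has the same image as $c$ under $f_t^n$. Such a point $(p,q)$ satisfies $p_j^{d^n}=1$ for all $j$, hence $q^{d-1}=1$. This leaves finitely many candidates, independent of $t$. For each of them, the last coordinate of $f_t^n(p,q)$ is a polynomial in $t$. By induction on $n$, it has the form
\[\big(t\,l(p)-(d-1)q\big)^{d^{n-1}}+Q(t),\]
where $\deg Q<d^{n-1}$, and $\deg Q<d^{n-1}-1$ if $d\geq3$. Suppose that it equals the polynomial attached to $c$. The leading coefficient gives $|l(p)|=k$, so $p=(1,\ldots,1)$. If $d\geq3$, the next coefficient gives $q=1$, and if $d=2$ we have $q=1$ already. This proves the claim.

Now consider the divisor $\mathcal C:=\{J_F(y)=0\}\subset\E\times\Pb^k$ and the finite morphism $(F,y)\mapsto(F,f^n(y))$ on it. The points of $\mathcal C$ lying in a fiber of length one form an open set, which we have just shown to be non-empty. Its image in $\E$ is open, since $\mathcal C$ is flat over $\E$. Every $F$ in this image which satisfies (G1) also satisfies (G3)$_n$.
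\end{proof}

\section{Positivity on the fiber product}\label{sec:positivity}

\subsection{Statement}
Put $\PP:=\Pb^{2k+1}$. We write the points of $\PP\times\PP$ as $(z,w)$, with $z=(x,y)$, $w=(u,v)$ and $x,y,u,v\in\C^{k+1}$. Let $F\in\E$, let $N\geq1$, and let $\omega$ be a bihomogeneous form on $\Pb^k\times\Pb^k$, \emph{possibly zero}. Define
\begin{align*}
X_N&:=\{z\in\PP:\ F^N(x)=F^N(y)\},\\
T_N^\omega&:=\{(z,w)\in X_N\times\PP:\ D_xF^N u=D_yF^N v,\ \ \omega(F^N(y),D_yF^N v)=0\}.
\end{align*}
Neither $x$ nor $y$ vanishes on $X_N$, so the linear projections $x,y:X_N\to\Pb^k$ are finite. As $X_N$ is defined by $k+1$ equations, it has pure dimension $k$. Put
\[\Delta_N:=\{z\in X_N:\ f^{N-1}(x)=f^{N-1}(y)\}.\]

\begin{definition}
An irreducible component $Y$ of $T_N^\omega$ is \emph{admissible} if its projection to $X_N$ is an irreducible component $Z$ of $X_N$ which is not contained in $\Delta_N$.
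\end{definition}

At a general point of $Z$, both $D_xF^N$ and $D_yF^N$ are invertible. The solutions $w$ of $D_xF^Nu=D_yF^Nv$ then form the projective tangent space to $Z$, which is a $\Pb^k$ with homogeneous coordinates $D_yF^Nv$. Hence $Y\subset\widehat Z$ and
\begin{equation}\label{eq:s}
\dim Y=k+s,\qquad\text{where } s:=k \text{ if }\omega=0,\quad s:=k-1\text{ if }\omega\neq0.
\end{equation}

\begin{theorem}\label{thm:positivity}
Assume that $F$ satisfies \textup{(G1)}, \textup{(G2)} and \textup{(G3)}$_n$ for all $n$, and fix $\omega$. There are constants $c_1,c_2>0$ such that, for all large $N$ and every admissible component $Y$ of $T_N^\omega$ with projection $Z$,
\[\xi^{s+1}H^{k-1}\cdot Y\leq c_1\,d^{N}\deg Z\qquad\text{and}\qquad\xi^{s+2}H^{k-2}\cdot Y\geq c_2\,d^{2N}\deg Z.\]
\end{theorem}

Both bounds come from Lemma~\ref{lem:bezout}.

\subsection{The upper bound}
The variety $\widehat Z$ is a component, of codimension $k+1$, of the subset of $Z\times\PP$ defined by the equations $D_xF^Nu=D_yF^Nv$. These have bidegree $(d^N-1,1)$. If $\omega=0$, then $Y=\widehat Z$ and
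\[\xi^{k+1}H^{k-1}\cdot Y\leq\xi^{k+1}H^{k-1}(d^NH+\xi)^{k+1}\cdot(Z\times\PP)=(k+1)\,d^N\deg Z.\]
If $\omega\neq0$ has total degree $a$, then $Y$ is a component of the divisor cut on $\widehat Z$ by a form of bidegree at most $(ad^N,a)$. Therefore
\[\xi^{k}H^{k-1}\cdot Y\leq a\,\xi^{k}H^{k-1}(d^NH+\xi)^{k+2}\cdot(Z\times\PP)=a(k+2)\,d^N\deg Z.\]

\subsection{The lower bound}
We exhibit components of $Y\cap\{u=0\}$ of large degree and large slope.

By \eqref{eq:degree}, the hypersurfaces $C_n$ are pairwise distinct and their degrees tend to infinity. If $\omega\neq0$, Lemma~\ref{lem:web} gives an integer $i\geq2$ such that $\omega$ does not vanish identically on $\widehat{C_i}$. If $\omega=0$, take $i=2$. This integer does not depend on $N$. Assume $N>i$, write $x_j:=f^j(x)$ and $y_j:=f^j(y)$, and let $R$ be an irreducible component of the hypersurface
\[\{z\in Z:\ y_{N-i}\in C\}\subset Z.\]

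\step{Step 1: Only one critical point is met.}
We show that, for general $z\in R$, the only critical point among $x_0,\ldots,x_{N-1},y_0,\ldots,y_{N-1}$ is the term $y_{N-i}$.

Suppose that $x_{N-j}$ or $y_{N-j}$ lies in $C$ for all $z\in R$, where $1\leq j\leq N$. Since $\dim R=k-1$ and all the maps involved are finite, the image of $R$ under $z\mapsto x_N=y_N$ is $C_j$. It is also $C_i$, so $j=i$.

It remains to exclude that $x_{N-i}\in C$ on $R$. In that case, (G3)$_i$ gives $x_{N-i}=y_{N-i}$ at a general point $z\in R$, hence $x_{N-1}=y_{N-1}$. As $i\geq2$, this point is not critical, so $f$ is injective near it. The equation $x_N=y_N$ then forces $x_{N-1}=y_{N-1}$ on a Euclidean neighborhood of $z$ in $Z$. This contradicts $Z\not\subset\Delta_N$.

Consequently, for general $z\in R$, the matrix $D_xF^N$ is invertible and $D_yF^N$ has rank $k$. By the implicit function theorem, $y:Z\to\Pb^k$ is a local biholomorphism at $z$, and hence so is $y_{N-i}$. The form $J_F(F^{N-i}(y))$ thus vanishes to order one along $R$. Summing over all components $R$, we get
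\begin{equation}\label{eq:sumR}
\sum_R\deg R=d^{N-i}\deg J_F\,\deg Z\geq d^{N-i}\deg Z.
\end{equation}

\step{Step 2: The kernel of $D_yF^N$ gives a component of $Y\cap\{u=0\}$.}
For general $z\in R$, let $\kappa(z)$ span the kernel of $D_yF^N$. Let $\Gamma_R\subset\PP\times\PP$ be the closure of the set of points $\big(z,(0,\kappa(z))\big)$. It is birational to $R$.

Fix a general $z\in R$. The solutions $w$ of $D_xF^Nu=D_yF^Nv$ form a $\Pb^k$ with homogeneous coordinates $v$. The fiber $Y_z$ of $Y$ over $z$ is a closed subset of this $\Pb^k$, of dimension at least $s$. If $\omega=0$, it is the whole $\Pb^k$, so it contains $\kappa(z)$.

Assume $\omega\neq0$. By (T), the image of $D_yF^N$ is the tangent space to the cone over $C_i$ at the general point $F^N(y)$. By the choice of $i$, the form
\[v\longmapsto\omega(F^N(y),D_yF^Nv)\]
is therefore non-zero. It is invariant under translation by multiples of $\kappa(z)$, so every irreducible component of its zero set contains $\kappa(z)$. The fiber $Y_z$ lies in this zero set and has dimension at least $k-1$, so it contains one of these components.

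In both cases, $\Gamma_R\subset Y\cap\{u=0\}$. Conversely, a point of $Y$ with $u=0$ satisfies $D_yF^Nv=0$. Near a general point of $R$ in $Z$, the matrix $D_yF^N$ is singular only along $R$, where its kernel is spanned by $\kappa$. Hence $\Gamma_R$ is an irreducible component of $Y\cap\{u=0\}$. Its codimension in $Y$ is $s+1$, so Lemma~\ref{lem:bezout} gives
\begin{equation}\label{eq:sumGamma}
\xi^{s+2}H^{k-2}\cdot Y\geq\sum_R\xi H^{k-2}\cdot\Gamma_R.
\end{equation}

\step{Step 3: The kernel has large slope.}
Put $j:=N-i-1$. By (G2), the points $z\in R$ such that $y_j$ lies in the first projection of $\Sigma_F$ form a set of dimension at most $k-3$. Cut $\Gamma_R$ by $k-2$ general hyperplanes in the variable $z$, and let $\gamma$ be a component of the resulting curve. No point of $\gamma$ lies over this set, and the conclusion of Step~1 holds at a general point of $\gamma$.

On the normalization of $\gamma$, consider the morphisms to $\Pb^k$ given by $y$, $v$ and
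\[v':=D_yF^j\,v,\qquad v'':=D_{y_j}F\,v'.\]
By Step~1 they are well defined, and $D_{F(y_j)}F\,v''=0$ at a general point, hence everywhere. Since $(y_j,v'')$ never lies in $\Sigma_F$, the vector $\adj(D_{y_j}F)\,v''$ vanishes nowhere. It defines the morphism $v'$. Applying (D) twice, we find
\[d^j\deg y+\deg v\ \geq\ \deg v'\ =\ k(d-1)\deg y_j+\deg v''\ \geq\ 2d^j\deg y.\]
Here $\deg y=H\cdot\gamma$, because $y$ has no zero on $X_N$, and $\deg v=\xi\cdot\gamma$, because $u=0$ on $\gamma$. Thus $\xi\cdot\gamma\geq d^jH\cdot\gamma$. Summing over $\gamma$ gives
\[\xi H^{k-2}\cdot\Gamma_R\geq d^{N-i-1}\deg R.\]
With \eqref{eq:sumR} and \eqref{eq:sumGamma}, this proves the lower bound of Theorem~\ref{thm:positivity}, with $c_2=d^{-2i-1}$.\qed

\section{Sparsity and degree growth: proof of the main results}\label{sec:proof}

Let $\B\subset\E$ be the set of maps which satisfy (G1) and fail (G3)$_n$ for some $n$. For $F\in\B$, let $n(F)\geq1$ be the least such $n$. We have to show that $\B$ is not dense.

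\subsection{Curves of small slope}

\begin{proposition}\label{prop:curves}
There is an integer $n_0\geq0$, depending only on $k$ and $d$, with the following property. Let $F\in\B$ and $N\geq1$, and assume that $n:=n(F)\geq N+n_0$. Then there is an irreducible subvariety $W\subset X_N$ of dimension $k-1$ such that:
\begin{enumerate}
\item $W\not\subset\Delta_N$, and the projection $y$ maps $W$ onto $C_{n-N}$;
\item for general $(z,w)\in\widehat W$ and every linear subspace $\Lambda\subset\PP$ of codimension $k-2$ containing $z$, there is an irreducible curve $\gamma\subset\widehat W\cap(\Lambda\times\PP)$ through $(z,w)$ with $\xi\cdot\gamma<2H\cdot\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $f^{n-1}|_C$ is birational, the degree of $f^n:C\to C_n$ lies between $2$ and $d^k$. Choose an irreducible component $V$ of
\[\{(x,y)\in C\times C:\ f^n(x)=f^n(y)\}\subset\Pb^k\times\Pb^k\]
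which has dimension $k-1$ and is not the diagonal. Both projections $V\to C$ are finite of degree at most $d^k$. The two hyperplane classes agree numerically on $V$, because their multiples by $d^n$ do. So the $k$ multidegrees of $V$ are equal, and at most $d^k\deg C$.

Let $V^\sharp\subset\C^{k+1}\times\C^{k+1}$ be the closure of the set of pairs of vectors lying over $V$. It is an irreducible cone of codimension $k+1$. Its degree $\delta$ is the sum of the multidegrees of $V$, so $\delta\leq k\,d^k\deg C$. Thus $b:=(k+1)(\delta-1)$ is bounded in terms of $k$ and $d$, and we choose $n_0$ so that $d^{n_0}$ exceeds this bound.

\step{Step 1: Construction of $W$.}
On $V^\sharp\cap\{x\neq0,\,y\neq0\}$, we have $F^n(x)=\rho\,F^n(y)$ for a nowhere vanishing regular function $\rho$. It is homogeneous of degree $d^n$ in $x$ and of degree $-d^n$ in $y$. The hypersurface $\{\rho=1\}$ is the punctured cone over a closed subset of $X_n$. Let $W_0$ be an irreducible component of this subset. It has dimension $k-1$ and maps finitely onto $V$. Put
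\[j:=n-N,\qquad\Psi(x,y):=(F^j(x),F^j(y)),\qquad W:=\Psi(W_0)\subset X_N.\]
A general point of $V$ is a pair of distinct points of $C$ which are not identified by $f^{n-1}$. This gives (1).

\step{Step 2: Vector fields of degree $b$ on $W_0$.}
Let $\zeta$ be a general point of the cone over $W_0$. It is a smooth point of $V^\sharp$, and the tangent space at $\zeta$ to the cone over $W_0$ is the kernel of $d\rho$. Let $\tau$ be a vector in this tangent space.

There are $k+1$ forms of degree $\delta$ which vanish on $V^\sharp$ and have independent differentials at $\zeta$: take the equations of general linear projections of $V^\sharp$ onto hypersurfaces, as in \cite[proof of Theorem~1]{Mumford}. Cramer's rule, applied to their Jacobian matrix, gives a polynomial vector field $\chi$, with homogeneous components of degree $b$, which annihilates these forms and satisfies $\chi(\zeta)=\tau$. It is tangent to $V^\sharp$ near $\zeta$, so it preserves the ideal of $V^\sharp$. The derivative $\chi\rho$ is therefore regular wherever $\rho$ is. Put
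\[\chi':=\chi+d^{-n}(\chi\rho)\cdot(0,y).\]
The field $(0,y)$ is tangent to $V^\sharp$, and the derivative of $\rho$ along it is $-d^n\rho$. Hence $\chi'\rho=0$ on $\{\rho=1\}$, and $\chi'$ is tangent to the cone over $W_0$. Moreover $\chi'(\zeta)=\tau$, and the components of $\chi'$ are sections of $\mathcal O_{W_0}(b)$.

\step{Step 3: Pushing forward.}
By (T), a general point of $\widehat W$ can be written $(z,w)=(\Psi(\zeta),D_\zeta\Psi\,\tau)$, with $\zeta$ and $\tau$ as in Step~2. Let $\Lambda\ni z$ have codimension $k-2$. As $\dim W_0=k-1$, there is an irreducible curve $\gamma_0\subset W_0\cap\Psi^{-1}(\Lambda)$ through $\zeta$. The rational map
\[(\Psi,\ D\Psi\,\chi'):\gamma_0\dashrightarrow\widehat W\cap(\Lambda\times\PP)\]
sends $\zeta$ to $(z,w)$. Its first component has degree $d^j\deg\gamma_0$. By (D), its second component has degree at most $(d^j-1+b)\deg\gamma_0<2d^j\deg\gamma_0$. The closure $\gamma$ of its image satisfies (2).
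\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Assume by contradiction that $\B$ is dense in $\E$. By Proposition~\ref{prop:generic}, for each $m$ the set $\{F\in\B:n(F)\leq m\}$ is not dense. So a dense subset of $\B$ remains dense when we impose a lower bound on $n(F)$.

\step{Step 1: Choice of $\omega$.}
Suppose that there is a non-zero polynomial $\omega_F(y,v)$ in the variables $(F,y,v)$, bihomogeneous in $(y,v)$, such that $\omega_F$ vanishes on $\widehat{C_{n(F)}}$ for a dense set of maps $F\in\B$. In this case, fix such an $\omega$, replace $\B$ by this dense set, and put $s:=k-1$. If there is no such polynomial, put $\omega:=0$ and $s:=k$.

\step{Step 2: A smallest family containing the varieties $\widehat W$.}
Fix $N\geq1$. For each $F\in\B$ with $n(F)\geq N+n_0$, choose $W_F$ as in Proposition~\ref{prop:curves}. Call a closed subset of $\E\times\PP\times\PP$ \emph{large} if it contains $\{F\}\times\widehat{W_F}$ for a dense set of such $F$. By (T), the formula
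\begin{equation}\label{eq:push}
(z,w)\longmapsto(F^N(y),D_yF^Nv)
\end{equation}
defines a dominant rational map $\widehat{W_F}\dashrightarrow\widehat{C_{n(F)}}$. Hence the closed set $\{(F,z,w):(z,w)\in T_N^{\omega_F}\}$ is large. By Noetherianity, it contains a minimal large subset $\Y_N$. If a union of two closed sets is large, then so is one of them, because $\E$ and the $\widehat{W_F}$ are irreducible. So $\Y_N$ is irreducible. We give it its reduced structure, and let $\B_N$ be the dense set of maps $F$ with $\{F\}\times\widehat{W_F}\subset\Y_N$.

\begin{claim}
For general $F\in\E$, every irreducible component of the fiber $\Y_{N,F}$ is an admissible component of $T_N^{\omega_F}$.
\end{claim}

Let $\mathcal Z\subset\E\times\PP$ be the image of $\Y_N$ under $(F,z,w)\mapsto(F,z)$. The finite map $\mathcal Z\to\E\times\Pb^k$ given by $(F,y)$ is onto. Otherwise, some non-zero polynomial $P_F(y)$ would vanish on $C_{n(F)-N}$ for all $F\in\B_N$. By \eqref{eq:degree}, this hypersurface has degree at least $d^{n(F)-N}$. We would get $P_F=0$ as soon as $n(F)$ is large, hence for a dense set of $F$, which is absurd.

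Let $s'$ be the dimension of the general fiber of $\Y_N\to\mathcal Z$. The discussion preceding \eqref{eq:s} gives $s'\leq s$. The union of the fibers of dimension at least $k-1$ is closed, and it is large because $\dim W_F=k-1$. By minimality, $s'\geq k-1$. Suppose that $\omega=0$ and $s'=k-1$. Then the rational map $\Y_N\dashrightarrow\E\times\Pb^k\times\Pb^k$ given by \eqref{eq:push} is not dominant, for dimension reasons. An equation of its image vanishes on $\widehat{C_{n(F)}}$ for all $F\in\B_N$, contrary to the choice made in Step~1. Therefore $s'=s$ in all cases.

The points $(F,z,w)\in\Y_N$ such that $z\notin\Delta_N$ and the fiber over $(F,z)$ has dimension $s$ form an open set. It is non-empty, since $W_F\not\subset\Delta_N$. For general $F$, every component of $\Y_{N,F}$ has dimension $k+s$ and meets this open set. Its projection to $X_N$ then has dimension $k$ and is not contained in $\Delta_N$. In view of \eqref{eq:s}, the Claim follows.

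\step{Step 3: Choice of $N$.}
Countably many non-empty open subsets of $\E$ have a common point. We can thus choose $F_*$ which satisfies (G1), (G2) and every (G3)$_n$, with $\omega_{F_*}\neq0$ if $\omega\neq0$. We can also require that, for every $N$, the Claim holds at $F_*$ and $\Y_N$ is flat over a neighborhood of $F_*$. Put $r:=s+2$. By Theorem~\ref{thm:positivity}, applied to $F_*$ and $\omega_{F_*}$, there is an $N$ such that
\begin{equation}\label{eq:siu}
\xi^{r}H^{k-2}\cdot\Y_{N,F}>2r\,\xi^{r-1}H^{k-1}\cdot\Y_{N,F}
\end{equation}
for $F=F_*$. By flatness, \eqref{eq:siu} holds for general $F$. We fix this $N$.

\step{Step 4: One equation too many.}
Let $\mathbb G$ be the Grassmannian of linear subspaces of codimension $k-2$ in $\PP$, which is a point if $k=2$. Put
\[\mathcal S:=\{(F,\Lambda,z,w):\ (F,z,w)\in\Y_N,\ \Lambda\in\mathbb G,\ z\in\Lambda\}.\]
This is a Grassmann bundle over $\Y_N$, so it is integral. The generic fiber of $\mathcal S\to\E\times\mathbb G$ is an integral projective variety of dimension $r$. On it, \eqref{eq:siu} reads $\xi^r>r\,\xi^{r-1}\cdot(2H)$. By Theorem~\ref{thm:siu}, some positive multiple of $\xi-2H$ has a non-zero section on this fiber. It extends to a section $\sigma$ on the part of $\mathcal S$ lying over a non-empty open subset of $\E\times\mathbb G$.

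Let $\Omega\subset\mathcal S$ be the non-empty open set where $\sigma$ is defined and non-zero. Its image $\Omega'$ in $\Y_N$ is open. By minimality, $\Y_N\setminus\Omega'$ is not large, so there is $F\in\B_N$ such that $\{F\}\times\widehat{W_F}$ meets $\Omega'$. Take a general point $(z,w)\in\widehat{W_F}$, and then $\Lambda$ with $(F,\Lambda,z,w)\in\Omega$. The curve $\gamma$ given by Proposition~\ref{prop:curves} lies in the fiber of $\mathcal S$ over $(F,\Lambda)$. The section $\sigma$ is defined on all of $\gamma$ and is non-zero at $(z,w)$. This is impossible, since $(\xi-2H)\cdot\gamma<0$.

\medskip

Hence $\B$ is not dense. Together with Proposition~\ref{prop:generic}, this gives a non-empty open subset of $\E$ on which (G1) and all the (G3)$_n$ hold. Its image $U$ in $\End_d^k$ is open and has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
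For $f\in U$, the hypersurfaces $C_n$ are irreducible and, as $k\geq2$, their degrees are pairwise distinct. So $f$ is not PCF, and all PCF maps lie in $\End_d^k\setminus U$.
\end{proof}

\end{document}
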